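\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pol}{\mathcal P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\begin{center}
{\LARGE Multiplicities of eigenvalues of Schr\"odinger operators on the sphere $S^2$.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the $k$-th eigenvalue of a Schr\"odinger operator on the
two-dimensional sphere, with any smooth metric and potential, has
multiplicity at most $k+2$. For every $k\ge1$ we construct an operator
for which this multiplicity is $k+1$. This determines the maximal
multiplicity up to one. The best previous upper bound was $2k-1$, and
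the round sphere gives only about $2\sqrt k$.

The upper bound is obtained from Darboux transformations with degenerate
kernels, generated by pairs of eigenfunctions.
\end{abstract}

\section{Introduction}

In dimension two the topology of a manifold limits the degeneracy of its
spectrum. Let $g$ be a smooth metric and $q$ a smooth real function on the
sphere $S^2$, and let
\[
\lambda_0<\lambda_1\le\lambda_2\le\ldots
\]
be the eigenvalues of $-\Delta_g+q$. Then the multiplicity of $\lambda_k$ is
bounded in terms of $k$ alone. Denote by $m_k$ its maximum over all $g$ and
$q$. It is a classical problem to find how fast $m_k$ grows.

The first bound, quadratic in $k$, is due to S.-Y.~Cheng \cite{Ch}.
G.~Besson \cite{Be} proved that $m_k\le 2k+1$; for other surfaces see also
N.~Nadirashvili \cite{Na}. In \cite{HHN} M.~Hoffmann-Ostenhof,
T.~Hoffmann-Ostenhof and N.~Nadirashvili lowered the bound to $2k-1$ for
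$k\ge2$. A detailed account is given by P.~B\'erard and B.~Helffer
\cite{BH}. All these proofs count the nodal domains of an eigenfunction
with a zero of high order. On the other side, the round sphere shows that
$m_k\ge2[\sqrt k]+1$. To our knowledge the coefficient $2$ in the upper
bound has not been improved, even for $q=0$, and no examples growing
faster than $\sqrt k$ have been found.

We prove (Theorems \ref{upper} and \ref{lower}) that
\begin{equation}
k+1\le m_k\le k+2\qquad\mbox{for all } k\ge1 .
\label{main}
\end{equation}
Both values occur, since $m_1=m_2=3$. We do not decide between them for
$k\ge3$. The upper bound holds in particular for Laplace--Beltrami
operators. Our examples use a potential, and we do not claim that $k+1$ is
attained with $q=0$.

The method comes from the paper \cite{GS} by P.~G.~Grinevich and
M.~U.~Schmidt on conformal invariants of tori. They deform a
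two-dimensional Dirac operator by an expression quadratic in one of its
zero modes. All other solutions are carried along by integrating closed
bilinear 1-forms, so the zero-energy spectral data do not change. On the
sphere every closed 1-form is exact. Hence each oriented plane of
eigenfunctions generates such a deformation of the Schr\"odinger operator,
and it preserves both the multiplicity and the number $N$ of lower
eigenvalues. We follow these deformations until the potential concentrates
near finitely many points. The concentration provides a nonzero linear map
from the plane to a space of dimension $N+1$, continuous in the plane. The
Euler class of the tautological bundle over the Grassmannian then bounds
the multiplicity.

The examples rest on a simple observation: dipoles placed on a line, at the
angle $\pi/4$ to it, do not interact with each other.

\begin{remark}\rm
The transformation of Section \ref{sec:darboux} is classical. It is a
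composition of two Moutard transformations; see V.~B.~Matveev and
M.~A.~Salle \cite{MS}, and I.~A.~Taimanov and S.~P.~Tsarev \cite{TT}. For
potentials coming from holomorphic maps, the index and the nullity were
studied by S.~Montiel and A.~Ros \cite{MR}. A different topological
argument was applied to the multiplicity of $\lambda_1$ by B.~S\'evennec
\cite{Se}.
\end{remark}

\begin{remark}\rm
In Section \ref{sec:examples} we pass from an approximate multiplicity to an
exact one by the transversality method of Y.~Colin de Verdi\`ere
\cite{CdV}. The narrow wells used there are the usual approximations of
point interactions \cite{AGHH}.
\end{remark}

\section{Darboux transformations with degenerate kernels}
\label{sec:darboux}

By uniformization we may assume that $g=\rho g_0$, where $g_0$ is the round
metric. The eigenfunctions belonging to $\lambda_k$ are then the zero modes
of
\[
L=-\Delta-V,\qquad \Delta=\Delta_{g_0},\qquad V=\rho(\lambda_k-q).
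\]
Denote by $N(V)$ and $m(V)$ the index and the nullity of the quadratic form
\[
Q_V(u)=\int\left(|\nabla u|^2-Vu^2\right)dA .
\]
Thus $m(V)$ is the multiplicity of $\lambda_k$, and $N(V)\le k$. The form
depends only on the conformal structure and on the density $V\,dA$, so we
may work in any conformal coordinate $z=x+iy$. All solutions below are real.

If $Lu=Lv=0$, then the 1-form
\[
\beta(u,v)=v*du-u*dv\qquad(*dx=dy,\ *dy=-dx)
\]
is closed. For example, $\beta(\Re z^j,\Im z^j)=\frac12\,d|z|^{2j}$.

\begin{lemma}
\label{local}
Let $u_1,u_2,\psi$ be solutions of $Lu=0$ in a domain, with $u_1,u_2$
linearly independent. Let $d\omega=\beta(u_1,u_2)$, $dg_a=\beta(u_a,\psi)$,
and let $t$ be a constant such that $\tau=1+t\omega>0$. Then
\begin{equation}
\tilde u_a=\frac{u_a}{\tau},\qquad
\tilde\psi=\psi+t\,\frac{u_1g_2-u_2g_1}{\tau}
\label{darboux}
\end{equation}
are solutions for the potential $\tilde V=V+2\Delta\log\tau$, and
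\begin{equation}
\beta(\tilde u_1,\tilde u_2)=d(\omega/\tau),\qquad
\beta(\tilde u_a,\tilde\psi)=d(g_a/\tau).
\label{primitives}
\end{equation}
\end{lemma}

Proof of Lemma \ref{local}. We have $*d\omega=u_1du_2-u_2du_1$. Therefore
$\Delta\omega\,dA=2\,du_1\wedge du_2$ and
$\nabla u_a\cdot\nabla\omega\,dA=u_a\,du_1\wedge du_2$. This gives
$u_a\Delta\tau=2\nabla u_a\cdot\nabla\tau$, which is equivalent to
$\Delta\tilde u_a+\tilde V\tilde u_a=0$. The first formula in
(\ref{primitives}) is immediate. For the second one we compute
\[
\tau^2\beta(\tilde u_a,\tilde\psi)=\beta(u_a,\tau\tilde\psi)
=\tau\,dg_a-g_a\,d\tau-tu_a*(\psi\,d\omega+u_1dg_2-u_2dg_1),
\]
and the last bracket vanishes by the definition of $\beta$. In particular
$\beta(\tilde u_1,\tilde\psi)$ is closed, that is,
$\tilde u_1\Delta\tilde\psi=\tilde\psi\Delta\tilde u_1$. Since
$\tilde u_1\ne0$ on a dense set, $\tilde\psi$ is a solution.

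\medskip
We shall need the next lemma also for a potential with one singular point.

\begin{lemma}
\label{invariance}
Let $V\in L^p(S^2)$, $p>1$, be smooth outside at most one point. Let
$u_1,u_2\in H^1(S^2)$ be independent zero modes, let
$d\omega=\beta(u_1,u_2)$, and suppose that $1+t\omega>0$ on $S^2$. Then
$V$ and $V+2\Delta\log(1+t\omega)$ have the same nullity and the same index.
\end{lemma}

Proof of Lemma \ref{invariance}. By elliptic regularity the zero modes lie
in $W^{1,s}$ for some $s>2$. Their forms $\beta$ are closed, so they have
global primitives in $W^{1,s}\subset C^0$. Thus $\tilde V-V\in L^{s/2}$, and
the functions (\ref{darboux}) lie in $H^1$. A point has zero capacity, so
they are zero modes on the whole sphere.

The triples $(\psi,g_1,g_2)$, where $\psi$ is a zero mode and
$dg_a=\beta(u_a,\psi)$, form a space of dimension $m(V)+2$. By Lemma
\ref{local}, the map
$(\psi,g_1,g_2)\mapsto(\tilde\psi,g_1/\tau,g_2/\tau)$ sends it injectively
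to the corresponding space for $\tilde V$. Hence $m(V)\le m(\tilde V)$.
Since $1-t\omega/\tau=1/\tau$, the pair $\tilde u_1,\tilde u_2$ and the
parameter $-t$ transform $\tilde V$ back to $V$. So the nullities are equal.

The same holds for all parameters between $0$ and $t$. The eigenvalues are
continuous in the parameter and the nullity is constant. Therefore the
index is constant too.

\section{Harmonic polynomials and model operators}
\label{sec:models}

Here we describe the operators which will appear as rescaled limits of
Darboux transformations when $t\to\infty$.

\begin{definition}
A {\bf model} is a pair $P=(P_1,P_2)$ of linearly independent real harmonic
polynomials on $\C$ such that the primitives of $\beta(P_1,P_2)$ are bounded
below. We denote by $\omega_P$ the primitive with infimum zero, and by
$\Pi_P$ the span of $P_1,P_2$.
\end{definition}

\begin{lemma}
\label{normalform}
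All nonzero elements of $\Pi_P$ have the same degree $j\ge1$. After a change
of basis from $SL_2(\R)$ and a dilation of $\C$,
\begin{equation}
P_1+iP_2=z^j+\sum_{l=0}^{j-1}a_lz^l+\sum_{l=1}^{j-1}b_l\bar z^l .
\label{normal}
\end{equation}
Conversely, (\ref{normal}) is always a model, and the leading term of
$\omega_P$ is $\frac12|z|^{2j}$.
\end{lemma}

Proof of Lemma \ref{normalform}. Change the basis so that the leading
homogeneous parts $R_1,R_2$ are independent. The leading part of $\omega_P$
is the homogeneous primitive of $\beta(R_1,R_2)\ne0$. Its radial derivative
is $(R_1\partial_\theta R_2-R_2\partial_\theta R_1)/|z|$. If the degrees of
$R_1,R_2$ differ, this has mean zero on circles. The leading part then
changes sign, which is impossible. So $(R_1,R_2)$ is the image of
$(\Re z^j,\Im z^j)$ under an invertible matrix $A$, and the leading part is
$\frac12\det A\,|z|^{2j}$. Boundedness below means that $\det A>0$, and the
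lemma follows.

\medskip
We call $j$ the {\bf degree} of the model. The {\bf model operator} is
\[
H_P=-\Delta-2\Delta\log(1+\omega_P)\quad\mbox{on } L^2(\C),
\]
with the flat Laplacian. Its potential is real analytic and is
$O(|z|^{-3})$. So its negative spectrum consists of isolated eigenvalues of
finite multiplicity.

\begin{lemma}
\label{modelindex}
If $P$ has degree $j$, then $H_P$ has at least $2j-1$ negative eigenvalues.
The same is true with $1+\omega_P$ replaced by $c+\omega_P$, $c>0$.
\end{lemma}

Proof of Lemma \ref{modelindex}. The second assertion follows from the first
by scaling $P$. Let $P$ have the form (\ref{normal}). Transferred to
$S^2=\C\cup\infty$, the potential of $H_P$ lies in $L^p$ for all $p<2$. The
space $C_0^\infty(\C)$ is dense in $H^1(S^2)$, so the index on the sphere is
the number of negative eigenvalues of $H_P$.

By Lemma \ref{local} with $V=0$, the functions $P_a/(1+\omega_P)$ are zero
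modes, with the primitive $\omega_P/(1+\omega_P)\in[0,1]$. They lie in
$H^1(S^2)$. Lemma \ref{invariance} with $t=\sigma-1$ shows that the
potentials $2\Delta\log(1+\sigma\omega_P)$, $0<\sigma\le1$, all have the same
index. As $\sigma\to0$ they converge, after a dilation, locally smoothly to
$2\Delta\log(1+|z|^{2j})$. It remains to show that this limit has index at
least $2j-1$.

The limit is twice the area density of the round metric pulled back by
$z^j$. The Laplacian of this metric has the orthogonal finite-energy
eigenfunctions
\[
\left(\frac{|z|^j}{1+|z|^{2j}}\right)^{|l|/j}e^{il\theta},\qquad |l|<j,
\]
with eigenvalues $\frac{|l|}{j}\left(\frac{|l|}{j}+1\right)<2$ (compare
\cite{MR}). This proves the lemma.

\medskip
We now attach test functions to each model. Fix an integer $J\ge1$. Let
$\Pol$ be the space of real polynomials on $\C=\R^2$ of degree at most $J$.
Give it a rotation invariant scalar product for which homogeneous
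polynomials of different degrees are orthogonal. Let $Y$ be the product of
the Grassmannian of 2-planes in $\Pol$ and the Riemann sphere. A {\bf rule}
is a pair $(F,F_0)$, where $F:Y\to\Pol$ is a Lipschitz map and $F_0\in\Pol$.

On the sphere we shall use a direction field with one singular point. For
this reason each model of degree at most $J$ is considered in two versions,
with the direction fields
\[
e(z)=1\quad\mbox{({\bf unmarked})},\qquad
e(z)=z^2/|z|^2,\ \ e(0)=1\quad\mbox{({\bf marked})}.
\]
For $p\in\Pi_P$ define $T_zp\in\Pol$ by
\[
(T_zp)(w)=p\big(z+\delta_P(z)e(z)w\big),
\]
where $\delta_P(z)>0$ is fixed by the condition
$\|T_zP_1\wedge T_zP_2\|=1$. The square of this norm is a nonzero polynomial
in $\delta_P^2$ with nonnegative coefficients and no constant term, and it
does not depend on $e$. So $\delta_P(z)$ is unique, and it is smooth in $z$
and $P$.

Put $\zeta(z)=0$ in the unmarked case and $\zeta(z)=-\delta_P(z)e(z)/z$ in
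the marked case. We define
\begin{equation}
\Phi_P(p)(z)=\frac{(1-\omega_P(z))_+}{\delta_P(z)}\,
\big\langle F(T_z\Pi_P,\zeta(z)),\,T_zp\big\rangle .
\label{modeltest}
\end{equation}
This is a bounded function with compact support, linear in $p$.

\begin{lemma}
\label{generic}
There is a rule with the following property. For every marked or unmarked
model $P$ of degree at most $J$ there is $p\in\Pi_P$ such that at least one
of the following holds:
\begin{enumerate}
\item $\int\Phi_P(p)\,\varphi\ne0$ for some eigenfunction $\varphi$ of $H_P$
with a negative eigenvalue;
\item the model is marked and $\langle F_0,T_0p\rangle\ne0$.
\end{enumerate}
\end{lemma}

The proof is a dimension count based on Lemma \ref{modelindex}. It is given
in the Appendix.

\section{Darboux transformations and the upper bound}
\label{sec:upper}

\begin{theorem}
\label{upper}
For every smooth real potential $V$ on $S^2$,
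\[
m(V)\le N(V)+2 .
\]
Consequently, for any smooth $g$ and $q$, the eigenvalue $\lambda_k$ of
$-\Delta_g+q$ has multiplicity at most $k+2$.
\end{theorem}

Proof of the Theorem:

Write $K=\ker L$, $m=m(V)$, $N=N(V)$. We may assume $m\ge3$. We use the
$L^2$ scalar product on $K$. Constants below may depend on $V$.

\medskip
{\bf Step 1}: We reduce the theorem to the construction of a section.

Let $G$ be the Grassmannian of oriented 2-planes $\Pi\subset K$. Take a
positive orthonormal basis $u_1,u_2$ of $\Pi$, and let $\omega_\Pi$ be the
primitive of $\beta(u_1,u_2)$ with minimum zero. It does not depend on the
basis, and it is continuous in $\Pi$ in the $C^\infty$ topology. By Lemma
\ref{invariance}, each operator
\[
L_{\Pi,t}=L-2\Delta\log(1+t\omega_\Pi),\qquad t\ge0,
\]
has index $N$ and nullity $m$. Hence the spans $E_{\Pi,t}$ of the
eigenfunctions with negative eigenvalues form a vector bundle of rank $N$
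over $G\times[0,\infty)$. At $t=0$ the fibre does not depend on $\Pi$, so
this bundle is trivial.

The map $\Pi\mapsto[u_1+iu_2]$ identifies $G$ with a smooth quadric of
complex dimension $m-2$ in $\C P^{m-1}$. Up to sign, the Euler class $\xi$ of
the tautological plane bundle is the hyperplane class. Thus
$\xi^{m-2}\ne0$. Suppose that for some $t$ there is a continuous family of
nonzero linear maps
\begin{equation}
\Pi\longrightarrow E_{\Pi,t}\oplus\R,\qquad \Pi\in G.
\label{section}
\end{equation}
It is a nowhere vanishing section of the sum of $N+1$ copies of the dual
tautological bundle. Then $\xi^{N+1}=0$, so $N+1>m-2$, as required. We shall
construct (\ref{section}) for $t=1/\epsilon$ with $\epsilon$ small.

\medskip
{\bf Step 2}: We introduce local scales and pass to rescaled limits.

By a chart at $x\in S^2$ we mean an orientation preserving inverse
stereographic projection $\kappa_x:\C\cup\infty\to S^2$ with $\kappa_x(0)=x$
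which is isometric at $0$. Fix a point $x_0$ and a chart $\kappa_{x_0}$. In
the coordinate $z=\kappa_{x_0}^{-1}$, the vector field $z^2\partial_z$
vanishes only at $x_0$. For $x\ne x_0$ let $\kappa_x$ be the chart which
sends the positive real direction at $0$ to the direction of this field.

For $u\in K$ let $T_{x,r}u\in\Pol$ be the Taylor polynomial of degree $J$ of
$w\mapsto u(\kappa_x(rw))$. By unique continuation and compactness, we can
fix $J$ so large that
\begin{equation}
C^{-1}\|u\|\le\|T_{x,1}u\|\le C\|u\|,\qquad x\in S^2,\ u\in K.
\label{jets}
\end{equation}
Put $A(\Pi,x,r)=\|T_{x,r}u_1\wedge T_{x,r}u_2\|$ for an orthonormal basis of
$\Pi$. It does not depend on the direction of the chart. As in Section
\ref{sec:models}, it increases strictly from $0$ to $\infty$ with $r$.
Define $\delta(x)=\delta(\Pi,\epsilon,x)$ by
\[
A(\Pi,x,\delta(x))=\epsilon .
\]
This function is continuous in $\Pi$ and $x$. By (\ref{jets}),
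$A\ge C^{-2}r^{2J}$ for $r\le1$. So $\delta\to0$ uniformly as
$\epsilon\to0$.

\begin{lemma}
\label{blowup}
Let $r_n\to0$, $A_n=A(\Pi_n,x_n,r_n)$ and $\omega_{\Pi_n}(x_n)\le A_n$. Let
$v_{n1},v_{n2}$ be a positive basis of $\Pi_n$ whose image under
$T_{x_n,r_n}$ is orthonormal. Then, along a subsequence,
\[
v_{na}(\kappa_{x_n}(r_nz))\to P_a(z),\qquad
A_n^{-1}\omega_{\Pi_n}(\kappa_{x_n}(r_nz))\to\omega_P(z)+c
\]
locally smoothly, where $P$ is a model of degree at most $J$ and $c\ge0$. If
$\omega_{\Pi_n}(x_n)=0$, then $c=0$. For $\epsilon_n=A_n$ we also have
$\delta(\kappa_{x_n}(r_nz))/r_n\to\delta_P(z)$ locally uniformly.
\end{lemma}

Proof of Lemma \ref{blowup}. By (\ref{jets}), $\|v_{na}\|\le Cr_n^{-J}$. All
norms on $K$ are equivalent, so the derivatives of order greater than $J$ of
the rescaled functions are locally $O(r_n)$. Hence a subsequence converges
to an orthonormal pair in $\Pol$. The rescaled potential is $O(r_n^2)$, so
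the limits are harmonic.

The function $\omega_{\Pi_n}/A_n$ is a nonnegative primitive of
$\beta(v_{n1},v_{n2})$, and it is bounded at $x_n$. After rescaling, it
therefore subconverges to a nonnegative primitive of $\beta(P_1,P_2)$. Thus
$P$ is a model. Finally, the rescaled transition maps between charts at
points $O(r_n)$ apart subconverge to Euclidean motions. This gives the last
assertion.

\medskip
{\bf Step 3}: We prove two estimates which are uniform in $\Pi$.

\begin{lemma}
\label{estimates}
There is a constant $C$ such that, for all $\Pi\in G$ and all small
$\epsilon$,
\begin{equation}
C^{-1}\sqrt\epsilon\,\|u\|\le\|T_{x,\delta(x)}u\|\le C\sqrt\epsilon\,\|u\|
\qquad\mbox{if } u\in\Pi,\ \omega_\Pi(x)\le\epsilon,
\label{distortion}
\end{equation}
\begin{equation}
\int_{\{\omega_\Pi\le\epsilon\}}\delta^{-2}\,dA\le C .
\label{mass}
\end{equation}
\end{lemma}

Proof of Lemma \ref{estimates}. Choose an orthonormal basis $u_1,u_2$ of
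$\Pi$ whose images under $T_{x,\delta(x)}$ are orthogonal. The product of
the norms of these images is $\epsilon$, so we have to bound their ratio.
Suppose it is unbounded along a sequence with $\epsilon_n\to0$.

Let $c_{al}$ be the norm of the part of degree $l$ of $T_{x,1}u_a$. The
function $f_a(s)=\log\|T_{x,e^s}u_a\|$ differs by at most
$\frac12\log(J+1)$ from
\[
\max_{0\le l\le J}\,(ls+\log c_{al}).
\]
The interval $[\log\delta(x),0]$ splits into at most $2J+1$ intervals, on
each of which the maximizing indices $l_1,l_2$ are constant. The difference
$f_1-f_2$ is bounded at $s=0$ by (\ref{jets}), and it is unbounded at the
other end. Hence, along a subsequence, one of these intervals has fixed
indices $l_1\ne l_2$ and length tending to infinity.

Let $\log r_n$ be its midpoint. Then $r_n\to0$ and $r_n\ge\delta(x_n)$, so
Lemma \ref{blowup} applies. The polynomials $T_{x_n,r_n}u_a$, divided by
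their norms, subconverge to homogeneous polynomials of degrees $l_1$ and
$l_2$. Both lie in the plane $\Pi_P$ of the limiting model. This contradicts
Lemma \ref{normalform} and proves (\ref{distortion}).

Next we claim that there is $R$ such that, for small $\epsilon$ and
$\omega_\Pi(x)\le\epsilon$, the ball $B(x,R\delta(x))$ supports a function on
which the form of $L_{\Pi,1/\epsilon}$ is negative. Otherwise take
counterexamples with $R_n\to\infty$, $\epsilon_n\to0$, and apply Lemma
\ref{blowup} with $r_n=\delta(x_n)$. The rescaled potentials converge to
$2\Delta\log(1+c+\omega_P)$. By Lemma \ref{modelindex}, the limiting form is
negative on some function from $C_0^\infty(\C)$, a contradiction. With this
$R$ fixed, the last assertion of Lemma \ref{blowup} shows in the same way
that $\delta\ge\delta(x)/C$ on $B(x,5R\delta(x))$.

Since $L_{\Pi,1/\epsilon}$ has index $N$, at most $N$ of the balls
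$B(x,R\delta(x))$ can be pairwise disjoint. By the Vitali covering lemma,
$\{\omega_\Pi\le\epsilon\}$ is covered by at most $N$ balls
$B(x,5R\delta(x))$. The integral of $\delta^{-2}$ over each of them is
bounded. This proves (\ref{mass}).

\medskip
{\bf Step 4}: We construct the section. Take a rule $(F,F_0)$ from Lemma
\ref{generic}. Write $T_x=T_{x,\delta(x)}$ and
$\zeta(x)=\delta(x)/\kappa_x^{-1}(x_0)$. For $u\in\Pi$ put
\[
\Phi(u)(x)=\frac{(1-\omega_\Pi(x)/\epsilon)_+}{\delta(x)}\,
\big\langle F(T_x\Pi,\zeta(x)),\,T_xu\big\rangle,\qquad
\Phi_0(u)=\langle F_0,T_{x_0}u\rangle .
\]
For fixed $\epsilon$, the maps $\Phi:\Pi\to L^2(S^2)$ and $\Phi_0:\Pi\to\R$
are linear and depend continuously on $\Pi$. Let ${\rm pr}$ be the
orthogonal projection onto $E_{\Pi,1/\epsilon}$. We claim that for small
$\epsilon$ the map $({\rm pr}\circ\Phi,\Phi_0)$ is nonzero for every $\Pi$.

Suppose that it vanishes for some $\Pi_n$ and $\epsilon_n\to0$. Choose $x_n$
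with $\omega_{\Pi_n}(x_n)=0$, and apply Lemma \ref{blowup} with
$r_n=\delta(x_n)$. Along a subsequence we have one of two cases.
\begin{enumerate}
\item ${\rm dist}(x_n,x_0)/r_n\to\infty$. We use the coordinate $z$ given by
$\kappa_{x_n}(r_nz)$. The direction field tends to $1$ and $\zeta$ tends to
$0$, locally uniformly. We regard the limit $P$ as an unmarked model.
\item ${\rm dist}(x_n,x_0)/r_n$ is bounded. We use instead the coordinate
given by $\kappa_{x_0}(r_nz)$, which changes the limit by a Euclidean motion.
The direction field is $z^2/|z|^2$, and $\zeta$ tends to $-\delta_Pe/z$ for
$z\ne0$. We regard the limit $P$ as a marked model.
\end{enumerate}
Take $p=c_1P_1+c_2P_2$ from Lemma \ref{generic}, and put
$v_n=c_1v_{n1}+c_2v_{n2}$. In both cases
\begin{equation}
r_n\Phi(v_n)\to\Phi_P(p)\quad\mbox{in } L^2_{\rm loc}(\C),
\label{testlimit}
\end{equation}
and the coefficients of $r_n^2L_{\Pi_n,1/\epsilon_n}$ converge locally
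smoothly to those of $H_P$. In the marked case
$\langle F_0,T_0p\rangle=\lim\Phi_0(v_n)=0$. So in both cases the first
alternative of Lemma \ref{generic} holds: there are $\varphi$ and $\gamma>0$
with $H_P\varphi=-\gamma\varphi$ and $\int\Phi_P(p)\varphi\ne0$.

By (\ref{distortion}) at $x_n$, we have $\|v_n\|\le C\epsilon_n^{-1/2}$.
Using (\ref{distortion}) again, we get $\|T_xv_n\|\le C$ wherever
$\omega_{\Pi_n}\le\epsilon_n$. Now (\ref{mass}) gives
\begin{equation}
\|\Phi(v_n)\|_{L^2(S^2)}\le C .
\label{testbound}
\end{equation}

Given $\eta>0$, choose $\varphi'\in C_0^\infty(\C)$ with
$\|\varphi'-\varphi\|<\eta$ and $\|(H_P+\gamma)\varphi'\|<\eta$. Let
$\varphi_n$ be the function on the sphere equal to $r_n^{-1}\varphi'(z)$. For
large $n$,
\[
\big\|(r_n^2L_{\Pi_n,1/\epsilon_n}+\gamma)\varphi_n\big\|<\eta .
\]
Hence the component of $\varphi_n$ orthogonal to $E_{\Pi_n,1/\epsilon_n}$ has
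norm at most $\eta/\gamma$. By assumption $\Phi(v_n)$ is orthogonal to
$E_{\Pi_n,1/\epsilon_n}$. So (\ref{testlimit}) and (\ref{testbound}) give
\[
\left|\int_\C\Phi_P(p)\,\varphi'\right|
=\lim_{n\to\infty}\left|\int_{S^2}\Phi(v_n)\,\varphi_n\right|
\le\frac{C\eta}{\gamma}.
\]
Letting $\eta\to0$ we get $\int\Phi_P(p)\varphi=0$, a contradiction. Thus
the section (\ref{section}) exists, and Theorem \ref{upper} is proved.

\begin{example}\rm {\bf The round sphere}. Let $V=2$, so that $N=1$ and $K$
consists of the linear functions on $\R^3$. Then $G=S^2$, and $\omega_\Pi$ is
a height function plus a constant. The Darboux transformations move $V\,dA$
by conformal dilations, and as $t\to\infty$ the potential concentrates at the
minimum of $\omega_\Pi$. This minimum runs over the whole sphere, including
$x_0$. Here $m=N+2$, so the summand $\R$ in (\ref{section}) cannot be
dropped.
\end{example}

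\section{Potentials with large multiplicities}
\label{sec:examples}

\begin{theorem}
\label{lower}
For every $k\ge1$ there is a smooth real potential $V$ on $S^2$ with
$N(V)=k$ and $m(V)=k+1$. In other words, the eigenvalues of $-\Delta-V$
satisfy
\[
\lambda_{k-1}<\lambda_k=\ldots=\lambda_{2k}=0<\lambda_{2k+1}.
\]
\end{theorem}

Proof of the Theorem:

We work in a stereographic coordinate $z$ and write all densities with
respect to the Lebesgue measure.

\medskip
{\bf Step 1}: We define the interaction matrix of $k$ dipoles.

Fix distinct real points $x_1,\ldots,x_k$. Let $D$ be the derivative in the
direction $\varsigma=e^{i\pi/4}$. Fix a disc $O$ at a positive distance from
the real axis, and a probability density $\nu\in C_0^\infty(O)$. Put
$\mathcal H=\{\phi\in H^1(S^2):\int\phi\nu=0\}$.

For small $W\in C_0^\infty(O)$ the form $Q_W$ is coercive on $\mathcal H$.
Let $G_W(x,y)$ be its Green function there. Let $h_W$ minimize $Q_W$ under
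the condition $\int h\nu=1$. For $\alpha\in\R^k$ define a symmetric matrix
$M(W,\alpha)$, with indices $0,\ldots,k$, by
\[
M_{00}=Q_W(h_W),\qquad M_{0i}=-Dh_W(x_i),\qquad M_{ii}=\alpha_i,
\]
\[
M_{ij}=-D_xD_yG_W(x_i,x_j)\qquad(i,j\ge1,\ i\ne j).
\]
We have $h_0=1$, and $G_0(x,y)$ differs from $-\frac1{2\pi}\log|x-y|$ by a
function of $x$ plus a function of $y$. For real $x\ne y$,
\[
D_xD_y\log|x-y|=\Re\frac{\varsigma^2}{(x-y)^2}=0 .
\]
Therefore $M(0,0)=0$.

Put $\phi_0=1$ and
\[
\phi_i(z)=D_xG_0(x_i,z)=\frac1{2\pi}\Re\frac{\varsigma}{z-x_i}+{\rm const}.
\]
The first variations of $Q_W(h_W)$, $h_W$ and $G_W$ at $W=0$ are $-\int W$,
$G_0W$ and $G_0WG_0$. So the first variation of $M_{ij}$ is
$-\int W\phi_i\phi_j$, for $0\le i<j$ and for $i=j=0$.

The functions $1$, $\phi_i$ ($i\ge1$) and $\phi_i\phi_j$ ($1\le i<j$) are
linearly independent on $O$. Indeed, a relation between them extends to an
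identity of rational functions in two independent variables $z,\bar z$. The
term $(z-x_i)^{-1}(\bar z-x_j)^{-1}$ occurs only in $\phi_i\phi_j$, so the
products are absent from the relation. The remaining functions have
different poles.

Hence we can restrict $W$ to a finite-dimensional space on which
$(W,\alpha)\mapsto M(W,\alpha)$ is a local diffeomorphism at $0$ to the space
of symmetric matrices. Fix a small closed ball $B$ around $0$ in these
parameters. By degree theory, every continuous map which is uniformly close
enough to $M$ on $B$ has a zero. All limits below are uniform on $B$.

\medskip
{\bf Step 2}: We replace each dipole by two narrow wells.

For small $s>0$ put $p_i^\pm=x_i\pm s\varsigma/2$. Fix a radial probability
density $\sigma\in C_0^\infty(\{|z|<1\})$. For each of the $2k$ points $p$
put $\sigma_p(z)=r^{-2}\sigma((z-p)/r)$ and
$\ell_p(\phi)=\int\phi\sigma_p$. We write $G_W(\sigma_p,\sigma_{p'})$ for the
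integral of $G_W$ against these two densities. Define
\[
V=W+\sum_pc_p\sigma_p,\qquad
\frac1{c_p}=G_W(\sigma_p,\sigma_p)+b_i\quad\mbox{for } p=p_i^\pm,
\]
where
\[
b_i=-G_W(p_i^+,p_i^-)+\tfrac12s^2\alpha_i .
\]
For fixed $s$ and $r\to0$, the numbers $c_p$ are positive and tend to zero.
We have
\[
Q_V=Q'-\sum_pc_p\ell_p^2,\qquad Q'=Q_W-S,\qquad
S(\phi)=\sum_pc_p\int(\phi-\ell_p(\phi))^2\sigma_p .
\]
By the Poincar\'e inequality on discs,
$0\le S(\phi)\le C\max c_p\int|\nabla\phi|^2$. So for small $r$ we have
$S\le\frac12Q_W$ on $\mathcal H$. Define $G'$ and $h'$ for $Q'$ as in Step 1.

Introduce variables $y_p$ and the form
\[
Q'(\phi)-2\sum_py_p\ell_p(\phi)+\sum_p\frac{y_p^2}{c_p}.
\]
Completing the squares in $y$ shows that it has the same index and nullity
as $Q_V$. Now write $\phi=y_0h'+\phi'$ with $\phi'\in\mathcal H$, and complete
the square in $\phi'$ instead. We find that $N(V)$ and $m(V)$ are the index
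and the nullity of the form in $2k+1$ variables
\begin{equation}
Q'(h')\,y_0^2-2y_0\sum_p\ell_p(h')y_p+\sum_p\frac{y_p^2}{c_p}
-\sum_{p,p'}G'(\sigma_p,\sigma_{p'})\,y_py_{p'} .
\label{finite}
\end{equation}

Let $r\to0$. If $f$ is a combination of the $\sigma_p$ with bounded
coefficients, then $G_Wf$ has bounded oscillation on each of the small
discs. The resolvent identity and the bound $S\le\frac12Q_W$ give
\[
0\le G'(f,f)-G_W(f,f)\le2S(G_Wf)=O(\max c_p).
\]
Also $S(h_W)=O(r^2)$. So $h'-h_W$ is $O(r)$ in $H^1$, and
$\ell_p(h'-h_W)=O(r|\log r|^{1/2})$. Therefore (\ref{finite}) converges to
\begin{equation}
Q_W(h_W)\,y_0^2-2y_0\sum_ph_W(p)y_p
+\sum_ib_i\big(y_{p_i^+}^2+y_{p_i^-}^2\big)
-\sum_{p\ne p'}G_W(p,p')\,y_py_{p'} .
\label{points}
\end{equation}

\medskip
{\bf Step 3}: We let the wells in each pair approach each other.

Substitute $y_{p_i^\pm}=w_i\pm y_i/s$ in (\ref{points}), and let $s\to0$. The
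block of the variables $y_0,\ldots,y_k$ converges to $M(W,\alpha)$. The
coefficient of $w_i^2$ is
\[
-4G_W(p_i^+,p_i^-)+s^2\alpha_i\to-\infty .
\]
The coefficient of $w_iy_i$ is zero, and all other coefficients stay
bounded. So for small $s$ the block of the variables $w_1,\ldots,w_k$ is
negative definite, and its Schur complement converges to $M(W,\alpha)$.

Choose first $s$ and then $r$ small enough. The $w$-block of (\ref{finite})
is then negative definite on all of $B$. Its Schur complement is continuous
in $(W,\alpha)$ and uniformly close to $M$. By Step 1 it vanishes at some
point of $B$. At this point $N(V)=k$ and $m(V)=k+1$. This proves Theorem
\ref{lower}, and with it (\ref{main}).

\section{Appendix. The choice of the rule}

Here we prove Lemma \ref{generic}. The rules form a Banach space. The
property required of a model is unchanged by changes of basis from
$SL_2(\R)$ and by dilations. For unmarked models it is also unchanged by
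translations. So it is enough to consider the models (\ref{normal}), with
$a_{j-1}=0$ in the unmarked case. The number of real parameters is
\begin{equation}
4j-4\quad\mbox{(unmarked)},\qquad 4j-2\quad\mbox{(marked)}.
\label{parameters}
\end{equation}

Fix such a model $P^0$. By Lemma \ref{modelindex} there is $\gamma>0$ such
that $-\gamma$ is not an eigenvalue of $H_{P^0}$ and there are $n\ge2j-1$
eigenvalues below $-\gamma$. The coefficients of $\omega_P$ are locally
Lipschitz in $P$, and so is the potential of $H_P$ in the supremum norm.
Hence, for $P$ near $P^0$, the spectral subspace of $H_P$ below $-\gamma$ has
a basis $\varphi_1(P),\ldots,\varphi_n(P)$ which is Lipschitz in $P$ with
values in $L^2$.

Let $\Psi_P(F,F_0)$ be the vector with components
\[
\int\Phi_P(P_a)\,\varphi_i(P),\qquad a=1,2,\quad i=1,\ldots,n.
\]
In the marked case we add the two components $\langle F_0,T_0P_a\rangle$. The
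map $\Psi_P$ is linear and bounded, locally uniformly in $P$. For a fixed
rule it is Lipschitz in $P$. Its target has dimension at least $4j-2$ in the
unmarked case and at least $4j$ in the marked case. Both numbers exceed
(\ref{parameters}). We need a rule with $\Psi_P(F,F_0)\ne0$ for all $P$.

\begin{lemma}
\label{onto}
The map $\Psi_P$ is surjective.
\end{lemma}

Proof of Lemma \ref{onto}. We first check that the continuous map
$z\mapsto(T_z\Pi_P,\zeta(z))\in Y$ is injective on $\C\setminus0$. Suppose
that $z$ and $z'$ have the same image. The bases $T_zP$ and $T_{z'}P$ both
span unit area, so they differ by a matrix of determinant $\pm1$. Comparing
the terms of degree $j$ gives $\delta_P(z)=\delta_P(z')$. In the marked case
$\zeta=-\delta_P/\bar z$, so $z=z'$. In the unmarked case the terms of degree
$j$ coincide, so the matrix is the identity. The coefficient of $w^{j-1}$ in
$T_z(P_1+iP_2)$ then gives $z=z'$.

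Now take a linear functional which vanishes on the image of $\Psi_P$. Since
$T_0P_1,T_0P_2$ are independent and $F_0$ is arbitrary, it does not involve
the two additional components. So it is given by two linear combinations
$\chi_1,\chi_2$ of the $\varphi_i$ such that, for every $F$,
\[
\int\frac{(1-\omega_P)_+}{\delta_P}\,
\big\langle F(T_z\Pi_P,\zeta(z)),\ \chi_1T_zP_1+\chi_2T_zP_2\big\rangle=0 .
\]
Lipschitz functions are dense in $C(Y)$. Hence the image in $Y$ of the
$\Pol$-valued measure with density
$\delta_P^{-1}(1-\omega_P)_+(\chi_1T_zP_1+\chi_2T_zP_2)$ is zero. By
injectivity the measure itself is zero. Thus $\chi_1=\chi_2=0$ on the
nonempty open set $\{\omega_P<1\}$. These functions are real analytic, so
they vanish identically, and the functional is zero. The lemma is proved.

\medskip
Choose a finite-dimensional space $Z$ of rules which $\Psi_{P^0}$ maps
isomorphically onto its target. The same holds for $\Psi_P$ when $P$ lies in
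a small closed ball $B$ around $P^0$. Let $U_B$ be the set of rules $f$ with
$\Psi_P(f)\ne0$ for all $P\in B$. It is open, because $B$ is compact.

It is also dense. For a given rule $f$ and $f'\in Z$, the rule $f+f'$ lies
outside $U_B$ only if
\[
f'=-(\Psi_P|_Z)^{-1}\Psi_P(f)\qquad\mbox{for some } P\in B .
\]
The right-hand side is a Lipschitz map from $B$ to a space of higher
dimension, so its image has measure zero.

Countably many balls $B$ cover the parameter spaces of both types and of all
degrees $j\le J$. By the Baire theorem the corresponding sets $U_B$ have a
common element. This rule satisfies Lemma \ref{generic}.

\end{document}
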